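\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\C{{\mathbb C}}
\newcommand{\Cd}{{\C^d}}
\newcommand{\ltd}{{L^2(\R^d)}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ba}{{\mathcal B}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Phaseless sampling as a convex problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The magnitudes of the short-time Fourier transform $Vf$ with Gaussian window determine every $f\in\ltd$ up to a global phase if they are sampled on a fine square-root lattice, or on a suitable uniformly discrete set. These uniqueness theorems leave open how $f$ is to be found. We show that the problem is convex. There is a uniformly discrete set $\Lambda\subseteq\R^{2d}$ such that every $f\in\ltd$ is, up to a global phase, the only solution $h$ of
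$$
|Vh(\lambda)|\le|Vf(\lambda)|\quad(\lambda\in\Lambda),\qquad Vh(a)=|Vf(a)|,
$$
where $a\in\Lambda$ is the position of the largest sample. No lifting, initial guess or assumption on $f$ is needed. The solution obeys a local Lipschitz estimate whose constants do not depend on $f$. Consequently, a clipped Griffin--Lim iteration converges to the signal from every starting point, and Hermite expansions with $N$ terms are recovered from $O(N)$ samples by one cone program. Moreover, PhaseLift is exact for all signals, and its stability is controlled by a spectral gap of the samples. The main tool is a Harnack inequality for quotients of entire functions whose real part is controlled only on $\Lambda$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$ be the normalized Gaussian on $\R^d$. We identify $(x,\omega)\in\R^{2d}$ with $z=x-i\omega\in\Cd$ and put $\varphi_z(t)=e^{2\pi i\omega\cdot t}\varphi(t-x)$. The short-time Fourier transform (STFT) of $f\in\ltd$ with window $\varphi$ is
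$$
Vf(z)=\langle f,\varphi_z\rangle=\int_{\R^d}f(t)\varphi(t-x)e^{-2\pi i\omega\cdot t}\,dt .
$$
If $\Lambda\subseteq\Cd$ is a fine lattice, then frame theory recovers $f$ from the values of $Vf$ on $\Lambda$ by a stable linear method. In diffraction imaging, audio processing and quantum tomography one only has the magnitudes
$$
b_\lambda\coloneqq|Vf(\lambda)|,\qquad\lambda\in\Lambda .
$$
The phaseless sampling problem is to recover $f$ from them, up to a factor in the unit circle $\T$.

Even uniqueness is delicate. For $d=1$ it fails on every lattice \cite{AW,GLbarrier}. Grohs and Liehr \cite{GL} proved it for fine square-root lattices, which are built from $\sqrt{\Z}=\{\pm\sqrt n:n\in\N_0\}$. Uniqueness sets of finite density were found in \cite{GLR}. Uniformly discrete ones, that is, sets whose points have mutual distances bounded below, were found in \cite{DGLT}.

The purpose of discretization, as stated in \cite{GL}, is to make the problem accessible to computation. Uniqueness does not achieve this, because the equations $|Vh(\lambda)|=b_\lambda$ are not convex. To our knowledge, no algorithm was known to recover every $f\in\ltd$ from phaseless samples of finite density with a single window. In this article we show that, on suitable sets, all of the equations except one may be relaxed to inequalities. The remaining equation becomes linear once the global phase is fixed.

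\subsection{Main results}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $d\in\N$ there is a uniformly discrete set $\Lambda\subseteq\R^{2d}$ with the following property. Let $0\ne f\in\ltd$, and let $a\in\Lambda$ satisfy $b_a\ge\frac12\sup_{\lambda}b_\lambda$. Then $b_a>0$, and for $h\in\ltd$ these two conditions are equivalent:
\begin{enumerate}
\item $|Vh(\lambda)|\le b_\lambda$ for every $\lambda\in\Lambda$, and $Vh(a)=b_a$,
\item $h=\tau f$, where $\tau=b_a/Vf(a)\in\T$.
\end{enumerate}
For every $A\in\mathrm{GL}(2d,\R)$ and all sufficiently small $\alpha>0$, the square-root lattice $\alpha A(\sqrt\Z)^{2d}$ has the same property.
\end{theorem}

We call $a$ the \emph{anchor}. It is read off from the data. By the theorem, $\tau f$ is the unique solution of the convex program
\begin{equation}\label{eq:program}
\text{maximize }\ \re Vh(a)\quad\text{subject to}\quad|Vh(\lambda)|\le b_\lambda,\ \ \lambda\in\Lambda .
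\end{equation}

The proof uses only one property of $\Lambda$. Throughout, $B(a,r)$ is a closed ball in $\Cd$, and $|S|$ is the Lebesgue measure of a set $S$.

\begin{definition}\label{def:detecting}
Let $0<\theta<1$. A \emph{test set} of the ball $B=B(a,r)$ is a set
$$
S=\{z\in B:\re\big(p(z)\overline{q(z)}\big)\ge1\}\quad\text{with}\quad|S|\ge\theta|B|,
$$
where $p,q\in\C[z_1,\dots,z_d]$ have degree at most $r^2/\theta$. A set $\Lambda\subseteq\Cd$ is \emph{$\theta$-detecting at $a$} if it meets every ball of radius $\theta$ and every test set of every ball $B(a,r)$ with $r\ge1$. It is \emph{$\theta$-detecting} if this holds at every $a\in\Cd$.
\end{definition}

For every $\theta$ there are uniformly discrete $\theta$-detecting sets, and fine square-root lattices are $\theta$-detecting as well (Section \ref{sec:detecting}). Theorem \ref{thm:main} is the noiseless case of the next estimate, with $\nu=a$. Other choices of $\nu$ allow the anchor to be moved through the time-frequency plane.

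\begin{theorem}\label{thm:estimate}
There are constants $\theta\in(0,\frac1{100}]$ and $C\ge1$, depending only on $d$, such that the following holds. Let $a,\nu\in\Cd$, let $\Lambda$ be $\theta$-detecting at $a$, and let $0\ne f\in\ltd$ satisfy
\begin{equation}\label{eq:anchor}
|Vf(\lambda)|e^{-|\lambda-\nu|^2}\le2|Vf(a)|e^{-|a-\nu|^2},\qquad\lambda\in\Lambda .
\end{equation}
Then every $h\in\ltd$ satisfies
\begin{equation}\label{eq:estimate}
|V(f-h)(z)|\le C\,e^{C|z-a|^2+2|a-\nu|^2}\,\mathcal E_a(f,h),\qquad z\in\Cd,
\end{equation}
where
$$
\mathcal E_a(f,h)\coloneqq|V(f-h)(a)|+\sup_{\lambda\in\Lambda}e^{-|\lambda-a|^2}\big(|Vh(\lambda)|-|Vf(\lambda)|\big)_+ .
$$
\end{theorem}

The estimate is linear in the violation of the constraints, and its constants are the same for all signals. The Gaussian growth in $|z-a|$ cannot be avoided (Remark \ref{rem:sharp}).

For the remaining results we fix this $\theta$ and a uniformly discrete $\theta$-detecting set $\Lambda$. Constants hidden in $\lesssim$ and $O(\cdot)$ depend only on $d$ and $\Lambda$. The Griffin--Lim method \cite{GriffinLim} alternates between a least squares fit and resetting all magnitudes to the measured ones. If one merely clips the magnitudes which are too large, the method always finds the signal.

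\begin{corollary}\label{cor:iteration}
Let $f,a,\tau$ be as in Theorem \ref{thm:main}, and let $h_0\in\ltd$ be arbitrary. Given $h_k$, put $c_a=b_a$, and for $\lambda\ne a$ let $c_\lambda$ be the point of the disc $\{|c|\le b_\lambda\}$ nearest to $Vh_k(\lambda)$. Let $h_{k+1}$ minimize $\sum_\lambda|Vh(\lambda)-c_\lambda|^2$. Then $h_k\to\tau f$ in $\ltd$, and
$$
|V(h_k-\tau f)(z)|\lesssim\frac{e^{C|z-a|^2}}{\sqrt{k+1}}\,\|h_0-\tau f\|_2,\qquad z\in\Cd .
$$
\end{corollary}

Let $\mathcal H_n$ be the span of the Hermite functions of total degree at most $n$. On this space, \eqref{eq:program} reduces to a second-order cone program with the optimal number of samples, up to a constant factor.

\begin{corollary}\label{cor:finite}
There is $C_1=C_1(d)$ with the following property. Let $n\ge1$ and $\Lambda_n=\Lambda\cap B(0,C_1\sqrt n)$, so that $\#\Lambda_n\lesssim\dim\mathcal H_n$. Let $0\ne f\in\mathcal H_n$, and let $a$ maximize $b_\lambda$ over $\Lambda_n$. Then $\tau f$, with $\tau=b_a/Vf(a)$, is the only $h\in\mathcal H_n$ such that $Vh(a)=b_a$ and $|Vh(\lambda)|\le b_\lambda$ for all $\lambda\in\Lambda_n$.
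\end{corollary}

Using many anchors at once gives a global stability theorem for the lifted program known as PhaseLift \cite{CSV}. Let $\gamma(f)$ be the spectral gap of the samples, that is, the largest $\gamma\ge0$ such that
\begin{equation}\label{eq:gap}
\gamma\,\min_{c\in\C}\sum_{\lambda\in\Lambda}b_\lambda^2|x_\lambda-c|^2\le\sum_{\lambda,\mu\in\Lambda}b_\lambda b_\mu e^{-2|\lambda-\mu|^2}|x_\lambda-x_\mu|^2
\end{equation}
for all $x\in\ell^\infty(\Lambda)$. We write $g\otimes f$ for the operator $\langle\,\cdot\,,f\rangle g$.

\begin{theorem}\label{thm:lift}
There is $\beta=\beta(d)>0$ such that the following holds. Let $0\ne f\in\ltd$, let $\varrho$ be a positive semidefinite trace class operator on $\ltd$, and put $b'_\lambda=\langle\varrho\varphi_\lambda,\varphi_\lambda\rangle^{1/2}$.
\begin{enumerate}
\item If $b'=b$, then $\varrho=f\otimes f$.
\item If $\gamma(f)>0$ and $\|b'-b\|_{\ell^2}\le\eps\|b\|_{\ell^2}$ with $\eps\le1$, then
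$$
\|\varrho-f\otimes f\|_{\mathrm{tr}}\lesssim\big(1+\gamma(f)^{-1/2}\big)\,\eps^{\beta}\,\|f\|_2^2 .
$$
\end{enumerate}
\end{theorem}

Part (1) says that the samples determine every pure state among all mixed states. For noisy data $y_\lambda\ge0$, the misfit $\varrho\mapsto\|b'-y\|_{\ell^2}^2$ is convex, and part (2) bounds the error of its near-minimizers. The length of the signal enters this bound only through $\gamma(f)$.

\subsection{Existing work on phaseless sampling and convex recovery}

Four lines of work are closest to this article.

\textbf{De Dios Pont, Greilhuber, Liehr and Taylor \cite{DGLT}.} These authors construct uniformly discrete uniqueness sets for every window which is a polynomial times a Gaussian. They use Warren's theorem and the Vapnik--Chervonenkis method to find points meeting large polynomial superlevel sets, and then apply a Remez inequality. Our detecting sets rest on the same counting idea, which we enforce at all centers and scales simultaneously. Their argument needs the two spectrograms to be close on the sampling set, and so it does not apply to inequalities. For the Gaussian window, their existence theorem follows from Theorem \ref{thm:main}, though without their explicit separation constant.

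\textbf{Grohs, Liehr and Rathmair \cite{GLR}.} They call $\Lambda$ a Liouville set if every function in the Fock space which is bounded on $\Lambda$ is constant. This gives Theorem \ref{thm:main} for the single signal $f=\varphi$. A general $f$ leads to quotients of entire functions, whose poles are unknown.

\textbf{Jaming and Rathmair \cite{JR}.} For $d=1$ they approximate $f$ by solving two semidefinite programs. At noise level $\eps$ they sample on a lattice of mesh $O(1/\sqrt{\log(1/\eps)})$, so the density grows without bound as $\eps\to0$. Their error bound involves a spectral gap, an idea which for this problem goes back to the continuous theory of Grohs and Rathmair \cite{GR}. The form of Theorem \ref{thm:lift}(2) is modeled on these results. Here one uniformly discrete set serves all signals and all noise levels, including zero.

\textbf{Bahmani and Romberg \cite{BR}, Goldstein and Studer \cite{GS}.} They introduced programs of type \eqref{eq:program}, now called PhaseMax. Their guarantees concern random measurement vectors in finite dimensions, and the required oversampling depends on the correlation between the signal and an anchor vector. Our anchor vector is the single atom $\varphi_a$, whose correlation $b_a/\|f\|_2$ with the signal can be arbitrarily small.

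\section{Preliminaries}

\subsection{Estimates for entire functions}

We write $z\cdot w=\sum_jz_jw_j$. The Bargmann transform $\Ba$ maps $\ltd$ linearly into the entire functions, maps $\mathcal H_n$ onto the polynomials of degree at most $n$, and satisfies $|Vh(z)|=|\Ba h(z)|e^{-\pi|z|^2/2}$. Moreover, $\|Vh\|_{L^2}=\|h\|_2$; see \cite[Sections 3.2 and 3.4]{Gro}. For $a\in\Cd$ we put $\Ba_ah(\zeta)=\Ba h(a+\zeta)e^{-\pi\zeta\cdot\bar a-\pi|a|^2/2}$, so that
\begin{equation}\label{eq:bargmann}
|Vh(a+\zeta)|=|\Ba_ah(\zeta)|\,e^{-\pi|\zeta|^2/2}.
\end{equation}

\begin{lemma}\label{lem:sampling}
Suppose that $\Lambda$ meets every ball of radius $\frac1{100}$. If $F$ is entire and $F(z)e^{-3|z|^2}\to0$ as $z\to\infty$, then
$$
\sup_{z\in\Cd}|F(z)|e^{-3|z|^2}\le2\sup_{\lambda\in\Lambda}|F(\lambda)|e^{-3|\lambda|^2}.
$$
Consequently, every $h\in\ltd$ satisfies
\begin{equation}\label{eq:sampling}
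|Vh(z)|\le2\sup_{\lambda\in\Lambda}|Vh(\lambda)|e^{-|\lambda-z|^2},\qquad z\in\Cd .
\end{equation}
If $\Lambda$ is also uniformly discrete, then $\|h\|_2^2\lesssim\sum_\lambda|Vh(\lambda)|^2\lesssim\|h\|_2^2$.
\end{lemma}

\begin{proof}
We may assume that the first supremum equals $1$ and is attained at $z_1$. The function $G(\zeta)=F(z_1+\zeta)e^{-3|z_1|^2-6\zeta\cdot\bar z_1}$ satisfies $|G(0)|=1$ and $|G(\zeta)|\le e^{3|\zeta|^2}$. By the Schwarz lemma, $|G(\zeta)-G(0)|\le22|\zeta|$ for $|\zeta|\le1$. Choose $\lambda=z_1+\zeta\in\Lambda$ with $|\zeta|\le\frac1{100}$. Then $|F(\lambda)|e^{-3|\lambda|^2}=|G(\zeta)|e^{-3|\zeta|^2}\ge\frac12$.

Applying this to $\Ba_zh$ and $\Lambda-z$ gives \eqref{eq:sampling}. Squaring \eqref{eq:sampling}, replacing the supremum by a sum and integrating gives the lower frame bound. The upper bound follows from the sub-mean value property of $|\Ba_\lambda h|^2$, since small balls around the points of $\Lambda$ are disjoint.
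\end{proof}

The next estimate is standard in potential theory.

\begin{lemma}\label{lem:log}
There is $K=K(d)\ge1$ with the following property. If $G$ is entire, $|G(z_0)|=1$ and $|G|\le e^M$ on $B(z_0,2s)$, then
$$
\int_{B(z_0,s)}\Big(\big|\log|G|\big|+s\big|\nabla\log|G|\big|\Big)\le KM\,|B(z_0,s)| .
$$
\end{lemma}

\begin{proof}
By scaling, let $z_0=0$ and $s=1$. All constants below depend only on $d$. The function $v=\log|G|$ is subharmonic, so its mean over $B(0,2)$ is at least $v(0)=0$. As $v\le M$, the mean of $|v|$ is at most $2M$. Testing against a cut-off function shows that the positive measure $\Delta v$ has mass $O(M)$ on $B(0,\frac32)$.

Inside this ball, $v$ is the sum of the potential of that mass and a harmonic function. The fundamental solution of $\Delta$ and its gradient are locally integrable, so the potential has norm $O(M)$ in $W^{1,1}(B(0,\frac32))$. The harmonic function therefore has $L^1$-norm $O(M)$, and its gradient is $O(M)$ on $B(0,1)$.
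\end{proof}

\subsection{Detecting sets}\label{sec:detecting}

We use two results from combinatorics.

\emph{Warren's theorem} \cite[Theorem 3]{Warren}: if $M\ge\ell$, then $M$ real polynomials $P_i$ of degree at most $2$ in $\ell$ variables realize at most $(8eM/\ell)^\ell$ patterns of nonzero signs. The same bound holds for the patterns of the conditions $P_i\ge0$, as one sees by adding a small positive constant to every $P_i$.

\emph{The Lov\'asz local lemma} \cite[Lemma 5.1.1]{AS}: let finitely many events $E_T$ be determined by independent random variables, and write $T'\sim T$ if $T'\ne T$ and the two events share a variable. If there are $x_T\in[0,1)$ with $\mathbb P(E_T)\le x_T\prod_{T'\sim T}(1-x_{T'})$, then with positive probability none of the events occurs.

\begin{proposition}\label{prop:existence}
For every $\theta\in(0,1)$ there is a uniformly discrete $\theta$-detecting set.
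\end{proposition}

\begin{proof}
\textbf{Step 1.} Put $\delta=\frac12\theta\,8^{-2d}|B(0,1)|$, and let $L\ge\sqrt{2d}/\theta$ be a large integer. We call the cubes $Q_k=L^{-1}(k+[0,1]^{2d})$, $k\in\Z^{2d}$, \emph{cells}. Let $Q_k'$ be the closed cube concentric with $Q_k$ of volume $(1-\delta)|Q_k|$. Choose $X_k\in Q'_k$ uniformly and independently, and put
\begin{equation}\label{eq:random}
\Lambda=\{X_k:k\in\Z^{2d}\}.
\end{equation}
Every such set is uniformly discrete and meets all balls of radius $\theta$.

A \emph{block} of level $j\ge1$ is a cube $T=2^j(k+[0,2]^{2d})$ with $k\in\Z^{2d}$. It consists of $m_j=(2^{j+1}L)^{2d}$ cells, and each cell lies in $4^d$ blocks of each level. Let $\mathcal S_j$ be the family of all sets $\{z\in B:\re(p\bar q)\ge1\}$, where $B$ is a ball and $p,q$ have degree at most $4^j/\theta$. Let $E_T$ be the event that $\Lambda$ misses some $S\in\mathcal S_j$ with $S\subseteq T$ and $|S|\ge2\delta|T|$.

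A ball of radius $r\ge1$ lies in a block $T$ of level $j$, where $2r\le2^j<4r$. Its test sets belong to $\mathcal S_j$ and have measure at least $2\delta|T|$. So $\Lambda$ meets all of them unless $E_T$ occurs.

\textbf{Step 2.} We bound $\mathbb P(E_T)$ by the double sampling argument of \cite{VC,HW}. Write $m=m_j$, and consider only the cells in $T$. A set in $\mathcal S_j$ is described by at most $\ell=c\,4^{jd}$ real parameters, with an integer $c=c(d,\theta)$. Whether it contains a given point is decided by two quadratic inequalities in these parameters. The ratio $t=m/\ell=(2L)^{2d}/c$ does not depend on $j$. By Warren's theorem, $\mathcal S_j$ cuts out at most $(32et)^{m/t}$ subsets of any $2m$ points.

Let $(X_k')$ be an independent copy of $(X_k)$. If $S\subseteq T$ and $|S|\ge2\delta|T|$, then the expected number of points $X'_k$ in $S$ is at least $L^{2d}(|S|-\delta|T|)\ge\delta m$. If $\delta m\ge8$, then by Chebyshev's inequality this number is at least $\delta m/2$ with probability at least $\frac12$. Hence $\mathbb P(E_T)$ is at most twice the probability that some $S\in\mathcal S_j$ contains none of the $X_k$ and at least $\delta m/2$ of the $X_k'$.

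Exchanging $X_k$ and $X'_k$ according to independent fair coins preserves the joint distribution. A fixed subset of at least $\delta m/2$ of the $2m$ points ends up entirely among the primed points with probability at most $2^{-\delta m/2}$. For large $L$ and all $j$ we obtain
$$
\mathbb P(E_T)\le2\,(32et)^{m_j/t}\,2^{-\delta m_j/2}\le e^{-\delta m_j/4}.
$$

\textbf{Step 3.} Put $x_T=e^{-\delta m_j/8}$ for a block of level $j$, and let
\begin{equation}\label{eq:pL}
p_L=4^d\sum_{j\ge1}e^{-\delta m_j/8}.
\end{equation}
This is the sum of $x_T$ over all blocks containing a given cell. Take $L$ so large that $p_L\le\delta/16$. Since $1-x\ge e^{-2x}$ on $[0,\frac12]$,
$$
x_T\prod_{T'\sim T}(1-x_{T'})\ge x_T\,e^{-2m_jp_L}\ge x_T^2\ge\mathbb P(E_T).
$$
By the local lemma, any finite number of the events $E_T$ can be avoided. The sets in $\mathcal S_j$ are closed, so the complement of $E_T$ is a closed subset of the compact space $\prod_kQ_k'$. Hence some choice of $(X_k)$ avoids all of these events.
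\end{proof}

\begin{proposition}\label{prop:sqrt}
Let $\theta\in(0,1)$ and $A\in\mathrm{GL}(2d,\R)$. Then $\alpha A(\sqrt\Z)^{2d}$ is $\theta$-detecting for all sufficiently small $\alpha>0$.
\end{proposition}

\begin{proof}
The set $\alpha\sqrt\Z$ divides $\R$ into gaps $[x,x')$ of length at most $\alpha$. In particular, $\alpha A(\sqrt\Z)^{2d}$ meets all balls of radius $\theta$ if $\alpha$ is small. Let $\mu$ be the measure which puts mass $x'-x$ at the left endpoint $x$ of each gap. If $J$ is a union of at most $k$ bounded intervals, then its indicator function is constant on all but at most $2k$ gaps. Any $2k$ gaps have total length at most $2\alpha\sqrt k$. Therefore $|\mu(J)-|J||\le2\alpha\sqrt k$.

Let $S$ be a test set of a ball of radius $r\ge1$, and put $S'=A^{-1}S$. Since $\re(p\bar q)$ has degree at most $2r^2/\theta$, every line meets $S'$ in at most $3r^2/\theta$ intervals. Moreover, $S'$ lies in a cube of side $2\|A^{-1}\|r$. Replacing Lebesgue measure by $\mu$ one coordinate at a time gives, for $\alpha\le1$,
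$$
\big|\mu^{\otimes2d}(S')-|S'|\big|\le8d\,\alpha\,\theta^{-1/2}\big(2\|A^{-1}\|+1\big)^{2d-1}r^{2d}.
$$
On the other hand, $|S'|\ge\theta|\det A|^{-1}|B(0,1)|\,r^{2d}$. For $\alpha$ small, independently of $S$, it follows that $\mu^{\otimes2d}(S')>0$. Thus $S'$ meets $\alpha(\sqrt\Z)^{2d}$.
\end{proof}

\section{Proof of the main results}

Let $F$ and $H$ be the entire functions attached to $f$ and $h$. Condition (1) of Theorem \ref{thm:main} implies that $1-H/F$ has nonnegative real part on $\Lambda$ and vanishes at the anchor. We want to apply the minimum principle. The obstacle is that this quotient may oscillate much faster than the spacing of $\Lambda$. The first lemma shows that in this case its real part is negative on a fixed proportion of a large ball. A detecting set notices such a proportion, however thin its components are.

\begin{lemma}\label{lem:oscillation}
There is $\eta=\eta(d)\in(0,1)$ with the following property. Let $N\ge1/\eta$, and let $U,F$ be entire functions such that
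\begin{enumerate}
\item $|U(w)|\le e^{N|w|^2}$ for all $w$, with equality at a point $w_1$ with $|w_1|=1$,
\item $F(0)=1$, and $|F|\le e^{\eta N}$ on $B(0,4)$.
\end{enumerate}
Then $\re(U\overline F)\le-e^{N/2}$ on a subset of $B(0,2)$ of measure at least $\eta|B(0,2)|$.
\end{lemma}

\begin{proof}
With $K$ from Lemma \ref{lem:log}, choose first $s\in(0,\frac1{16}]$ and then $\eta>0$ such that
$$
4^dK(8s+\eta s^{-2d})\le10^{-3},\qquad\pi\eta\le s,\qquad8\eta\le(s/2)^{2d}.
$$
Let $D=B(w_1,s)$ and $D^*=B(w_1,2s)\subseteq B(0,2)$. Define the entire function $G$ by
\begin{equation}\label{eq:factor}
U(w)=G(w)\exp\big(N+2N(w-w_1)\cdot\bar w_1\big).
\end{equation}
By (1), $|G(w_1)|=1$ and $|G(w)|\le e^{N|w-w_1|^2}$. Put
$$
m=\big|\log|G|\big|+\big|\nabla\log|G|\big|+\big|\log|F|\big|+\big|\nabla\log|F|\big| ,
$$
with $m=\infty$ at the zeros of $GF$. We apply Lemma \ref{lem:log} to $G$ on $D^*$ with $M=16Ns^2$, and to $F$ on $B(0,2)$ with $M=\eta N$. This gives
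$$
\int_{D^*}m\le KN(8s+\eta s^{-2d})|D^*|\le10^{-3}N|D| .
$$

For $w\in D$, the segment $w(t)=w+itw_1$, $0\le t\le\pi/N$, lies in $D^*$. By Fubini's theorem, $\int_D\int_0^{\pi/N}m(w(t))\,dt\,dw\le10^{-3}\pi|D|$. Markov's inequality now yields a set $D'\subseteq D$ with $|D'|\ge\frac12|D|$ on which
$$
m(w)\le\frac N{10}\qquad\text{and}\qquad\int_0^{\pi/N}m(w(t))\,dt\le\frac1{10}.
$$

Fix $w\in D'$. The functions $\log|G|$ and $\log|F|$ stay bounded along the segment, so it contains no zero of $GF$. By the Cauchy--Riemann equations, the derivative of $\log G$ in a unit direction has modulus at most $|\nabla\log|G||$, and the same holds for $F$. Together with \eqref{eq:factor} this shows that
$$
(U\overline F)(w(t))=(U\overline F)(w)\,e^{2iNt+\xi(t)},\qquad|\xi(t)|\le\tfrac1{10},
$$
and that $|(U\overline F)(w)|\ge e^{N-2Ns-N/10}\ge e^{3N/4}$. The factor $e^{2iNt}$ runs once around the circle. So for a quarter of all $t$, the argument of $(U\overline F)(w)e^{2iNt}$ is within $\pi/4$ of $\pi$. For these $t$,
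$$
\re(U\overline F)(w(t))\le-e^{3N/4}e^{-1/10}\cos\big(\tfrac\pi4+\tfrac1{10}\big)\le-\tfrac12e^{3N/4}\le-e^{N/2}.
$$
Let $E=\{w\in D^*:\re(U\overline F)(w)\le-e^{N/2}\}$. Then
$$
\frac\pi{4N}|D'|\le\int_0^{\pi/N}\big|\{w\in D':w(t)\in E\}\big|\,dt\le\frac\pi N|E| .
$$
Hence $|E|\ge\frac18|D|\ge\eta|B(0,2)|$.
\end{proof}

The next proposition is the Harnack inequality on which all our results rest. It concerns the quotient $u/F$.

\begin{proposition}\label{prop:harnack}
There are constants $\theta\in(0,\frac1{100}]$ and $\kappa,C_0\ge1$, depending only on $d$, such that the following holds. Let $\Lambda$ be $\theta$-detecting at $0$. Let $F$ and $u$ be entire functions such that $F(0)=1$, $|F(z)|\le4e^{3|z|^2}$, and $u(z)e^{-3|z|^2}$ is bounded. Suppose that, for some $\eps\ge0$,
$$
|u(0)|\le\eps\qquad\text{and}\qquad\re\big(u(\lambda)\overline{F(\lambda)}\big)\ge-\eps e^{7|\lambda|^2},\quad\lambda\in\Lambda .
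$$
Then $|u(z)|\le C_0\,\eps\,e^{\kappa|z|^2}$ for all $z\in\Cd$.
\end{proposition}

\begin{proof}
Put $\kappa=100/\eta$, and let $\theta\le1/(13\kappa)$. Further restrictions on $\theta$ appear in Step 2. We may assume that $u\ne0$. After dividing $u$ and $\eps$ by a positive number,
$$
\max_{z\in\Cd}|u(z)|e^{-\kappa|z|^2}=1 .
$$
Let the maximum be attained at a point of modulus $r$. We have to bound $\eps$ from below by a positive constant depending only on $d$.

\textbf{Step 1.} Suppose that $r\ge1$, and put $N=\kappa r^2$. On $B(0,4r)$ we have $|F|\le4e^{48r^2}\le e^{\eta N}$. So Lemma \ref{lem:oscillation} applies to $u(r\,\cdot)$ and $F(r\,\cdot)$. It shows that $\re(u\overline F)\le-e^{N/2}$ on a subset of $B=B(0,2r)$ of measure at least $\eta|B|\ge\theta|B|$.

Let $p$ and $q$ be the Taylor polynomials of $u$ and $F$ of degree $n=\lceil50N\rceil$. Both $|u|$ and $|F|$ are at most $e^{16N}$ on $B(0,4r)$. By Cauchy's estimates on complex lines through $0$, both $|u-p|$ and $|F-q|$ are at most $2^{-n}e^{16N}$ on $B$. Hence
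$$
|u\overline F-p\overline q|\le3\cdot2^{-n}e^{32N}\le1\quad\text{on }B .
$$
Since $n\le51\kappa r^2\le(2r)^2/\theta$, the set $\{z\in B:\re(p\overline q)\le1-e^{N/2}\}$ is a test set of $B$, defined by the polynomials $p/(1-e^{N/2})$ and $q$. It therefore contains a point $\lambda\in\Lambda$. As $N\ge100r^2$, we get
$$
-\eps e^{28r^2}\le\re\big(u(\lambda)\overline{F(\lambda)}\big)\le2-e^{N/2}\le-e^{28r^2}.
$$
Thus $\eps\ge1$.

\textbf{Step 2.} Suppose that $r<1$. The positive constants $r_0,c_1,c_2,c_3$ below depend only on $d$, and not on $\theta$. On $B(0,2)$ we have $|u|\le e^{4\kappa}$ and $|F|\le4e^{12}$. By Cauchy's estimates there is $r_0\in(0,\frac13)$ such that, on $B(0,3r_0)$, we have $|F|\ge\frac12$ and $\psi=u/F$ is $c_1$-Lipschitz. At the points of $\Lambda$ in this ball, $\re\psi=\re(u\overline F)/|F|^2\ge-4e^7\eps$. If $\theta\le r_0$, it follows that
$$
\re\psi\ge-4e^7\eps-c_1\theta\quad\text{on }B(0,2r_0).
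$$
The Borel--Carath\'eodory inequality, applied to $-\psi$ on complex lines through $0$, gives $|\psi|\le2(4e^7\eps+c_1\theta)+3\eps$ on $B(0,r_0)$. With $M(t)=\max_{B(0,t)}|u|$, this yields $M(r_0)\le c_2(\eps+\theta)$.

On the other hand, $M(1)\ge1$ because $r<1$, and $M(2)\le e^{4\kappa}$. By Hadamard's three circles theorem, $M(r_0)\ge c_3$. We finally require that $\theta\le c_3/(2c_2)$, and obtain $\eps\ge c_3/(2c_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Take $\theta$ from Proposition \ref{prop:harnack}. Since $f\ne0$, it follows from \eqref{eq:sampling} and \eqref{eq:anchor} that $Vf(a)\ne0$. Put $s=a-\nu$. For $g\in\ltd$ define the entire function $\mathcal Tg(\zeta)=e^{-2\zeta\cdot\bar s}\,\Ba_ag(\zeta)/\Ba_af(0)$. By \eqref{eq:bargmann},
\begin{equation}\label{eq:T}
|\mathcal Tg(\zeta)|=\frac{|Vg(a+\zeta)|}{|Vf(a)|}\exp\Big(\frac\pi2|\zeta|^2-2\re(\zeta\cdot\bar s)\Big).
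\end{equation}
In particular, $\mathcal Tg(\zeta)e^{-3|\zeta|^2}\to0$ as $\zeta\to\infty$. Let $F=\mathcal Tf$, $H=\mathcal Th$ and $u=F-H$. Then $F(0)=1$, and $\Lambda-a$ is $\theta$-detecting at $0$.

Let $\zeta=\lambda-a$ with $\lambda\in\Lambda$. Then $|\lambda-\nu|^2-|a-\nu|^2=|\zeta|^2+2\re(\zeta\cdot\bar s)$. So \eqref{eq:anchor} and \eqref{eq:T} give $|F(\zeta)|\le2e^{(1+\pi/2)|\zeta|^2}\le2e^{3|\zeta|^2}$. By Lemma \ref{lem:sampling},
\begin{equation}\label{eq:Fbound}
|F(z)|\le4e^{3|z|^2},\qquad z\in\Cd .
\end{equation}
Put $\eps=2e^{|s|^2}\mathcal E_a(f,h)/|Vf(a)|$. Then $|u(0)|\le\eps$. For $\zeta\in\Lambda-a$, we use \eqref{eq:T} and $2|\zeta||s|\le|\zeta|^2+|s|^2$ to get
$$
\re\big(u(\zeta)\overline{F(\zeta)}\big)\ge-|F(\zeta)|\big(|H(\zeta)|-|F(\zeta)|\big)_+\ge-\eps\,e^{(3+\frac\pi2+2)|\zeta|^2}\ge-\eps e^{7|\zeta|^2}.
$$
Proposition \ref{prop:harnack} yields $|u(\zeta)|\le C_0\eps e^{\kappa|\zeta|^2}$ on $\Cd$. By \eqref{eq:T} with $g=f-h$,
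$$
|V(f-h)(a+\zeta)|\le|Vf(a)|\,|u(\zeta)|\,e^{|s|^2}\le2C_0\,e^{\kappa|\zeta|^2+2|s|^2}\mathcal E_a(f,h).
$$
This is \eqref{eq:estimate} with $C=\max(2C_0,\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:existence} and \ref{prop:sqrt}, it suffices to treat an arbitrary $\theta$-detecting set, with $\theta$ from Theorem \ref{thm:estimate}. By \eqref{eq:sampling} we have $b_a>0$. Clearly (2) implies (1). If (1) holds, then $\mathcal E_a(\tau f,h)=0$, and $\tau f$ satisfies \eqref{eq:anchor} with $\nu=a$. Hence $V(\tau f-h)=0$, and so $h=\tau f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iteration}]
We combine Theorem \ref{thm:estimate} with the classical analysis of alternating projections \cite{CG}. By Lemma \ref{lem:sampling}, the map $h\mapsto Vh|_\Lambda$ is an isomorphism of $\ltd$ onto a closed subspace $\mathcal V\subseteq\ell^2(\Lambda)$. The set
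$$
\mathcal K=\{c\in\ell^2(\Lambda):c_a=b_a,\ |c_\lambda|\le b_\lambda\text{ for all }\lambda\}
$$
is convex, and it is compact because $b\in\ell^2$. By the preceding proof, $\mathcal V\cap\mathcal K$ consists of the single point $v=V(\tau f)|_\Lambda$. The sequences $v_k=Vh_k|_\Lambda$ satisfy $v_{k+1}=P_{\mathcal V}P_{\mathcal K}v_k$, where $P$ denotes the nearest point projection. With $d_k=\|v_k-P_{\mathcal K}v_k\|$ we have
$$
d_{k+1}\le\|v_{k+1}-P_{\mathcal K}v_k\|\le d_k,\qquad\|v_{k+1}-v\|^2\le\|v_k-v\|^2-d_k^2 .
$$
Hence $d_k\le\|v_0-v\|/\sqrt{k+1}$. Since $\mathcal E_a(\tau f,h_k)\le2d_k$, the pointwise bound follows from \eqref{eq:estimate} with $\nu=a$. By compactness, a subsequence of $(v_k)$ converges to a point of $\mathcal V\cap\mathcal K$, that is, to $v$. As $\|v_k-v\|$ is nonincreasing, the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
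For $g\in\mathcal H_n$, the function $\Ba g$ is a polynomial of degree at most $n$, so $r^{-n}\max_{|z|=r}|\Ba g|$ is nonincreasing in $r$. Since $(r/\sqrt n)^n\le e^{(r^2-n)/2}$, it follows that
\begin{equation}\label{eq:decay}
|Vg(z)|\le e^{-(|z|^2-n)_+}\max_{B(0,\sqrt n)}|Vg|,\qquad z\in\Cd .
\end{equation}
By \eqref{eq:sampling}, $\sup_\lambda b_\lambda\ge\frac12\|Vf\|_\infty$, whereas $|Vf|\le e^{-3}\|Vf\|_\infty$ outside $B(0,2\sqrt n)$. If $C_1\ge2$, then $a$ therefore lies in $B(0,2\sqrt n)$ and maximizes $b_\lambda$ over all of $\Lambda$.

Let $h\in\mathcal H_n$ satisfy the constraints, and put $m=\|V(\tau f-h)\|_\infty$. Only points outside $\Lambda_n$ contribute to $\mathcal E_a(\tau f,h)$, so this quantity is at most $me^{-(C_1-2)^2n}$. By \eqref{eq:decay}, the value $m$ is attained at a point $z$ with $|z-a|\le3\sqrt n$. Thus \eqref{eq:estimate} gives $m\le Ce^{9Cn-(C_1-2)^2n}\,m$. For large $C_1$ this forces $m=0$.
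\end{proof}

\section{Beyond a single anchor}

Let $\Lambda$ be uniformly discrete. For $\nu\in\Cd$ let $a(\nu)\in\Lambda$ be a maximizer of $\lambda\mapsto b_\lambda e^{-|\lambda-\nu|^2}$. Then \eqref{eq:anchor} holds for the pair $a(\nu),\nu$. A positive operator supplies a competitor $h$ for each of these anchors, and this is how the local estimates are combined.

\begin{proof}[Proof of Theorem \ref{thm:lift}]
\textbf{Step 1.} Let $W=\varrho^{1/2}$, so that $\|W\varphi_\lambda\|_2=b'_\lambda$. Choose $\sigma_\lambda\in\T$ with $Vf(\lambda)=\sigma_\lambda b_\lambda$, and unit vectors $\Phi_\lambda\in\ltd$ with $\sigma_\lambda W\varphi_\lambda=b'_\lambda\Phi_\lambda$. For $a,\mu\in\Lambda$ put
$$
\delta_\mu=|b'_\mu-b_\mu|,\qquad E_a=\sup_{\mu\in\Lambda}\delta_\mu e^{-|\mu-a|^2},\qquad h_a=W\Phi_a .
$$
Then $Vh_a(\mu)=\sigma_\mu b'_\mu\langle\Phi_a,\Phi_\mu\rangle$. It follows that $\mathcal E_a(f,h_a)\le2E_a$, and that
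$$
|V(f-h_a)(\mu)|\ge b_\mu\big(1-\re\langle\Phi_a,\Phi_\mu\rangle\big)-\delta_\mu=\tfrac12b_\mu\|\Phi_\mu-\Phi_a\|_2^2-\delta_\mu .
$$
Since $\delta_\mu\le E_ae^{|\mu-a|^2}$, Theorem \ref{thm:estimate} gives, for $a=a(\nu)$,
\begin{equation}\label{eq:local}
b_\mu\|\Phi_\mu-\Phi_a\|_2^2\lesssim E_a\,e^{C|\mu-a|^2+2|a-\nu|^2},\qquad\mu\in\Lambda .
\end{equation}

If $b'=b$, fix one anchor $a$. By \eqref{eq:local}, $b_\mu\Phi_\mu=b_\mu\Phi_a$, so $W\varphi_\mu=\langle\varphi_\mu,f\rangle\Phi_a$ for all $\mu$. The $\varphi_\mu$ form a frame. Hence $W=\Phi_a\otimes f$ and $\varrho=W^*W=f\otimes f$. This proves (1).

\textbf{Step 2.} Let $\lambda,\mu\in\Lambda$, and put
$$
a=a(\lambda),\qquad t=|a-\lambda|^2+|\lambda-\mu|^2,\qquad D_{\lambda\mu}=b_\lambda b_\mu e^{-2|\lambda-\mu|^2}\|\Phi_\lambda-\Phi_\mu\|_2^2 .
$$
By the choice of $a$, we have $b_\lambda\le b_ae^{-|a-\lambda|^2}$ and $b_\mu\le b_ae^{|\lambda-\mu|^2-|a-\lambda|^2}$. Hence $D_{\lambda\mu}\le4b_a^2e^{-t}$. Applying \eqref{eq:local} with $\nu=\lambda$ at the two points $\lambda$ and $\mu$, we also get $D_{\lambda\mu}\lesssim b_aE_ae^{4Ct}$. Put $\beta=1/(16C+4)$. The geometric mean of the two bounds with weights $1-2\beta$ and $2\beta$ is
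$$
D_{\lambda\mu}\lesssim b_a^{2-2\beta}E_a^{2\beta}e^{-t/2}.
$$
Since $\Lambda$ is uniformly discrete, the sum of $e^{-t/2}$ over all $\lambda,\mu$ is bounded uniformly in $a$, and $\|E\|_{\ell^2}\lesssim\|\delta\|_{\ell^2}\le\eps\|b\|_{\ell^2}$. By H\"older's inequality,
$$
\sum_{\lambda,\mu}D_{\lambda\mu}\lesssim\sum_{a\in\Lambda}b_a^{2-2\beta}E_a^{2\beta}\lesssim\eps^{2\beta}\|b\|_{\ell^2}^2 .
$$

\textbf{Step 3.} Let $\Psi_0$ be the mean of the $\Phi_\lambda$ with weights $b_\lambda^2$, and let $\Psi$ be a unit vector nearest to $\Psi_0$. Then $\|\Phi_\lambda-\Psi\|_2\le2\|\Phi_\lambda-\Psi_0\|_2$. Applying \eqref{eq:gap} to each coordinate of $\Phi_\lambda$ in an orthonormal basis gives
$$
\sum_\lambda b_\lambda^2\|\Phi_\lambda-\Psi\|_2^2\lesssim\gamma(f)^{-1}\eps^{2\beta}\|b\|_{\ell^2}^2 .
$$
Let $W_0=\Psi\otimes f$. Then $\|(W-W_0)\varphi_\lambda\|_2=\|b_\lambda'\Phi_\lambda-b_\lambda\Psi\|_2\le\delta_\lambda+b_\lambda\|\Phi_\lambda-\Psi\|_2$. By the frame bounds, the Hilbert--Schmidt norms satisfy
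$$
\|W-W_0\|_{\mathrm{HS}}\lesssim\big(\eps+\gamma(f)^{-1/2}\eps^\beta\big)\|f\|_2,\qquad\|W\|_{\mathrm{HS}}+\|W_0\|_{\mathrm{HS}}\lesssim\|f\|_2 .
$$
Part (2) follows from $\varrho-f\otimes f=W^*(W-W_0)+(W-W_0)^*W_0$.
\end{proof}

The local lemma served to make $\Lambda$ detecting at every point. For exact recovery one good anchor is enough, and a plain random perturbation of a lattice provides one.

\begin{theorem}\label{thm:random}
If $L$ is large enough in terms of $d$, then the random set \eqref{eq:random} almost surely has the following property. For every $0\ne f\in\ltd$ there is $a\in\Lambda$ with $b_a>0$ for which conditions (1) and (2) of Theorem \ref{thm:main} are equivalent. Moreover, Theorem \ref{thm:lift}(1) holds for every such $f$.
\end{theorem}

\begin{proof}
Call $X_k$ bad if $\Lambda$ is not $\theta$-detecting at $X_k$. In that case $E_T$ occurs for a block containing $Q_k$. This has probability at most $p_L$, with $p_L$ from \eqref{eq:pL}. By the ergodic theorem for the shifts of the independent perturbations, the bad points almost surely have asymptotic density at most $L^{2d}p_L$. This bound tends to $0$ as $L\to\infty$.

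Now let $f\ne0$, and let $\lambda_0$ maximize $b_\lambda$. Then $|a(\nu)-\nu|\le|\lambda_0-\nu|$, so the map $\nu\mapsto a(\nu)$ sends $B(\lambda_0,R)$ into $B(\lambda_0,2R)$. Let $a=a(\nu)$, and let $F$ be as in the proof of Theorem \ref{thm:estimate}. The bound \eqref{eq:Fbound} used only \eqref{eq:anchor} and Lemma \ref{lem:sampling}, so it holds whether or not $a$ is bad. By Cauchy's estimate, the complex gradient
$$
\partial F(0)=\frac{\partial(\Ba_af)(0)}{\Ba_af(0)}-2\,\overline{(a-\nu)}
$$
has length at most $4e^3$. So all $\nu$ with the same anchor lie in one ball of radius $2e^3$, and $B(\lambda_0,2R)$ contains at least $(R/(2e^3))^{2d}$ different anchors. For large $L$, the density bound shows that one of them is not bad. Theorem \ref{thm:estimate} applies at this anchor, which is all that the proofs of Theorem \ref{thm:main} and Theorem \ref{thm:lift}(1) require.
\end{proof}

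We close with three remarks on the scope of these results.

\begin{remark}[Noisy data and local programs]
Let $\Lambda$ be uniformly discrete and $\theta$-detecting. Suppose that $\|f\|_2\le M$, and that we are given numbers $y_\lambda$ with $b_\lambda\le y_\lambda\le b_\lambda+\eps$, where $0<\eps<M$. Any bounded noise takes this form after a constant is added. Let $\nu\in\Lambda$ satisfy $y_\nu\ge2\eps$, and let $a$ maximize $y_\lambda e^{-|\lambda-\nu|^2}$. Then $b_a\ge y_a/2$, so \eqref{eq:anchor} holds. Also $e^{|a-\nu|^2}\le y_a/y_\nu$.

Put $\Lambda'=\Lambda\cap B(a,\sqrt{\log(M/\eps)})$, and look for $h$ in the span of $\{\varphi_\lambda:\lambda\in\Lambda'\}$ with
$$
\|h\|_2\le M,\qquad|Vh(a)-y_a|\le\eps,\qquad|Vh(\lambda)|\le y_\lambda\quad(\lambda\in\Lambda').
$$
With $\tau=b_a/Vf(a)$, the orthogonal projection of $\tau f$ onto this span is a solution. Every solution has $\mathcal E_a(\tau f,h)\le3\eps$, and therefore
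$$
|V(\tau f-h)(z)|\le3C\eps\,(y_a/y_\nu)^2\,e^{C|z-a|^2}.
$$
This convex problem has $O\big((1+\log(M/\eps))^d\big)$ unknowns and constraints.
\end{remark}

\begin{remark}[Sharpness of the weight]\label{rem:sharp}
The two-bump example of Alaifari and Grohs \cite{AG} shows that the growth in \eqref{eq:estimate} has the right order. Let $f=\varphi+\frac12\varphi_w$ and $h=\varphi-\frac12\varphi_w$ with $|w|$ large, and take $a=\nu=0$. Since $|V\varphi_w(z)|=e^{-\pi|z-w|^2/2}$, condition \eqref{eq:anchor} holds and $\mathcal E_0(f,h)\le3e^{-\pi|w|^2/8}$. On the other hand, $|V(f-h)(w)|=1$. Hence $C\ge\pi/8$ is necessary, even for $\Lambda=\Cd$.
\end{remark}

\begin{remark}[Limitations]
All constants can be computed from the proofs, but the resulting density of $\Lambda$ is large and the exponent $\beta$ is small. We do not know the least density at which \eqref{eq:program} is exact. The uniformly discrete sets are obtained probabilistically, while the square-root lattices are explicit. Finally, we use the analyticity of the Bargmann transform in an essential way. Whether convex recovery from uniformly discrete sets is possible for the other windows of \cite{GL,DGLT} remains open.
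\end{remark}

\end{document}
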